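\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dy}{\Z[\frac12]}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Com}{\operatorname{Com}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{Measure Equivalences and Commensurations of Thompson's Group $F$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every measure equivalence of Thompson's group $F$ with itself is
induced by a unique measurable family of homeomorphisms of the real line, and
that under a strong ergodicity hypothesis these homeomorphisms are
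commensurations. The case of countable couplings is the description of
$\Com(F)$ by Burillo, Cleary and R\"over. We deduce that $F$ is not measure
equivalent to $T$, $V$ or $F\times F$. We also construct continuum many
inequivalent quasi-isometries of $F$, so that $\Com(F)$ is a proper subgroup of
the quasi-isometry group.
\end{abstract}

\maketitle

\section*{Introduction}

Much of the algebra of Thompson's group $F$ can be read off from its action on
the real line. The standard facts about $F$ and its simple relatives $T$ and
$V$ that we need can be found in Cannon, Floyd and Parry \cite{cfp}. In 2026,
OpenAI \cite{oai} proved that $F$ is not amenable; Kim and Lodha \cite{kl} give
a short account of the proof. One can therefore ask whether the action on the
line is visible to measured group theory, where all infinite amenable groups
look alike.

Using a reconstruction theorem of McCleary and Rubin, Brin \cite{brin} showed
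that automorphisms of $F$ are conjugations by piecewise linear maps. Burillo,
Cleary and R\"over \cite{bcr} extended this to isomorphisms between
finite-index subgroups and so determined the commensurator $\Com(F)$, whose
structure they analyzed further in \cite{add}. We replace commensurations by
Gromov's measure equivalence couplings. A commensuration gives a coupling whose
underlying space is countable, and any orbit equivalence between free
probability measure preserving actions gives a coupling as well.

We show that every coupling of $F$ with itself admits exactly one equivariant
map to $\Homeo(\R)$. No integrability or ergodicity is assumed. If the
commutator subgroup acts with finitely many strongly ergodic components, as it
does in the countable case, then this map takes its values in $\Com(F)$. Some
such hypothesis is needed, since we construct a bounded coupling whose
homeomorphisms are affine on no interval. The same construction shows that the
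embedding of $\Com(F)$ in the quasi-isometry group, established in \cite{bcr},
is not onto. The main theorem also implies that any group measure equivalent to
$F$ acts on the line with amenable kernel, and with image dense in
$\Homeo_+(\R)$ or $\Homeo(\R)$.

In the language of Bader, Furman and Sauer \cite{bfs}, we prove that $F$ is
taut relative to $\Homeo(\R)$. Theorems of this kind are known for higher rank
lattices \cite{furman}, for mapping class groups \cite{kida} and, for
integrable couplings, for surface groups acting on the circle \cite{bfs}. For
$F$, Tucker-Drob \cite{td} showed that $F$ and $F\times A$ are measure
equivalent for every amenable group $A$. His cocycle superrigidity theorem for
Bernoulli shifts, which builds on that of Popa \cite{popa}, now applies to $F$
too. We know of no earlier result describing arbitrary self-couplings of $F$.

Several ideas below are borrowed. Playing nonamenability against commuting
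elements is Popa's spectral gap principle \cite{popa}, and the almost invariant
set of standard leaves goes back to Farley \cite{farley}. Almost invariant
measures on finite subsets belong to the theory of extensive amenability
\cite{jmms}; they are used for $F$ in \cite{kl}, and by Jiang and Wu \cite{jw}
in their study of central sequences. The passage from self-couplings to other
groups is Furman's \cite{furman,bfs}. Simultaneous flips of the Farey
triangulation were studied by Parlier and \v Sari\'c \cite{ps}.

Section~\ref{sec:def} fixes notation, and Section~\ref{sec:sections} shows that
the stabilizer of a dyadic point fixes a point on the other side of a coupling.
We state and prove the main theorem in Section~\ref{sec:main} and apply it to
other groups in Section~\ref{sec:groups}. The exotic couplings and
quasi-isometries are built in Section~\ref{sec:qi}.

\section{Definitions}\label{sec:def}

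Maps act on the left. The group $\Homeo(\R)$ carries the compact-open topology,
and $\Homeo_+(\R)$ is its order preserving subgroup. As in \cite{bcr}, let $P$
be the group of piecewise linear homeomorphisms of $\R$ that preserve $\dy$,
have slopes in $\pm2^{\Z}$, and have a discrete set of breakpoints, all dyadic.
An element $f\in P$ is \emph{eventually integrally periodically affine} if near
each end of $\R$ it satisfies an identity $f(t+p)=f(t)+q$ with non-zero
integers $p$ and $q$, which may depend on the end.

We view $F$ as the group of those elements of $P$ which are integer
translations near both ends. It is dense in $\Homeo_+(\R)$ and transitive on
increasing triples of dyadic numbers. Its commutator subgroup $F'$ is simple
and consists of the compactly supported elements. We write $u(t)=t+1$, and
define the homomorphism $\chi\colon F\to\Z$ by $f(t)=t+\chi(f)$ for $t\gg0$.
For $s\in\dy$, let $L_s$ and $R_s$ be the subgroups supported in $(-\infty,s]$
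and $[s,\infty)$. The stabilizer of $s$ is $L_s\times R_s$.

A \emph{leaf} is an increasing piecewise linear map $\theta\colon[0,1]\to\R$
with finitely many breakpoints, all dyadic, with slopes in $2^{\Z}$, and with
$\theta(0)$ dyadic. The group $F$ acts by composition on the countable set
$\cW$ of leaves. Let $\cS\subset\cW$ be the set of \emph{standard} leaves
$t\mapsto(t+k)/2^j$, where $j\ge0$ and $k\in\Z$. Their images are the
\emph{standard intervals}. For every $f\in F$, the symmetric difference
$f\cS\sd\cS$ is finite.

A \emph{coupling} of two countable groups $G$ and $H$ is a non-zero standard
$\sigma$-finite measure space $(\Omega,m)$ with commuting free measure
preserving actions of $G$ and $H$, each having a fundamental domain of finite
measure. If a coupling exists, the groups are \emph{measure equivalent}. All
maps are measurable, and null sets are ignored. For example, an isomorphism
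between finite-index subgroups of $G$ and $H$ gives the countable coupling
obtained by dividing $G\times H$ by its graph.

In a \emph{self-coupling} of $F$, both $G$ and $H$ are copies of $F$. We fix
fundamental domains $X$ for $H$ and $Y$ for $G$. The formula
$\mu(B)=m(B\cap X)$, for $H$-invariant sets $B$, defines a finite $G$-invariant
measure on $\Omega/H$ which does not depend on $X$. Finitely many translates of
$X$ cover all but an arbitrarily small part of $Y$. So for each $\delta>0$
there is a $k$ with
\begin{equation}\label{eq:ac}
m(Y\cap B)\le\delta+k\mu(B)\quad\text{for all $H$-invariant sets $B$.}
\end{equation}
Define $\kappa\colon\Omega\to H$ by $\omega\in\kappa(\omega)X$, so that
$\kappa(h\omega)=h\kappa(\omega)$. For $h\in H$ and $y\in Y$, let $\gamma(h,y)$
be the element of $G$ for which $h\cdot y=\gamma(h,y)hy$ lies in $Y$. This
defines a measure preserving action of $H$ on $Y$. In the same way, $G$ acts on
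$X\cong\Omega/H$ by $g\cdot x=\kappa(gx)^{-1}gx$.

A \emph{section} is a map $\sigma\colon\Omega\to\R$ with
$\sigma(h\omega)=h(\sigma(\omega))$ for all $h\in H$. The group $G$ acts on
sections by $(g\sigma)(\omega)=\sigma(g^{-1}\omega)$.

An action on a finite measure space is \emph{strongly ergodic} if
$\mu(A_n)\mu(A_n^c)\to0$ whenever $\mu(gA_n\sd A_n)\to0$ for every group
element $g$. It has \emph{finitely many strongly ergodic components} if the
space is a finite union of invariant sets on each of which the action is
strongly ergodic.

\section{Invariant Sections}\label{sec:sections}

Throughout this section $\Omega$ is a self-coupling of $F$. Our aim is a
section fixed by the stabilizer of $0$ in $G$. The essential input is the
following theorem.

\begin{thm}[OpenAI \cite{oai}; see also \cite{kl}]\label{thm:na}
The group $F$ is not amenable.
\end{thm}

To apply it, we need to turn finite sets of points into group elements.

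\begin{lemma}\label{lem:round}
There is a map $r$ from the finite subsets of $\R$ to $F$ with the following
property. For each $h\in F$ there are finitely many non-empty open intervals
such that $r(hA)=h\,r(A)$ whenever $A$ meets all of them.
\end{lemma}

\begin{proof}
After a conjugation we may use the usual action of $F$ on $(0,1)$. Given $A$,
start with $[0,1)$ and keep bisecting every half-open interval that contains at
least two points of $A$. This ends in a partition $\Pi(A)$, say with $k$
pieces. Let $r(A)\in F$ map the $k$ pieces of the partition with division
points $1-2^{-i}$, $1\le i<k$, affinely onto those of $\Pi(A)$.

Choose a partition $\Pi$ into standard intervals which $h$ maps affinely onto
standard intervals, and suppose that $A$ meets both open halves of every piece
of $\Pi$. Then $\Pi(A)$ refines $\Pi$ and $\Pi(hA)$ refines $h\Pi$, and inside
each piece the remaining bisections correspond under $h$. Hence
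$\Pi(hA)=h\Pi(A)$. As $h$ is affine on the pieces of $\Pi(A)$, we get
$r(hA)=h\,r(A)$.
\end{proof}

Let $\cH$ be the real Hilbert space of functions $\xi$ on $\Omega\times\cW$
such that $\xi(h\omega,h\theta)=\xi(\omega,\theta)$ for all $h\in H$ and
\[
\|\xi\|^2=\int_X\sum_{\theta\in\cW}\xi(x,\theta)^2\,dm(x)<\infty .
\]
The group $G$ acts on $\cH$ by the linear isometries
$(g\xi)(\omega,\theta)=\xi(g^{-1}\omega,\theta)$.

\begin{prop}\label{prop:vector}
The subgroup $R_0$ of $G$ fixes a non-zero vector of $\cH$.
\end{prop}

\begin{proof}
Suppose not. Then no conjugate $R_n=u^nR_0u^{-n}$ fixes a non-zero vector. We
shall construct almost invariant probability measures on $H$.

\smallskip\noindent
\emph{Step 1: elements that move every leaf away.}
For a leaf $\theta$, let $\xi_\theta\in\cH$ be the indicator function of
$\{(\omega,\kappa(\omega)\theta):\omega\in\Omega\}$. Then
\begin{equation}\label{eq:coef}
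\langle g^{-1}\xi_{\theta'},\xi_\theta\rangle
=m\{x\in X:\kappa(gx)\theta'=\theta\}.
\end{equation}
Enumerate the leaves as $\theta_1,\theta_2,\dots$ and put
$\eta_n=\sum_{i=0}^{n-1}\sum_{j=1}^nu^{-i}\xi_{\theta_j}$. The vector of least
norm in the closed convex hull of $R_n\eta_n$ is fixed by $R_n$, so it is zero.
Hence there is $b_n\in R_n$ with $\langle b_n^{-1}\eta_n,\eta_n\rangle<1/n$.
Put $b_{n,i}=u^ib_nu^{-i}$ for $i\in\Z$. All the functions involved are
non-negative, so
\[
\langle b_{n,i}^{-1}\xi_{\theta'},\xi_\theta\rangle<1/n
\quad\text{for $0\le i<n$ and }\theta,\theta'\in\{\theta_1,\dots,\theta_n\}.
\]
Define $w_n\colon Y\times\Z\to H$ by $w_n(y,i)=\kappa(b_{n,i}y)$, and let
$\Prob_n$ be the normalized product measure on $Y\times\{0,\dots,n-1\}$.
Replacing $X$ by $hX$ on the right of \eqref{eq:coef} amounts to replacing
$\theta$ by $h^{-1}\theta$. Since finitely many such translates almost cover
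$Y$, we obtain
\begin{equation}\label{eq:escape}
\Prob_n(w_n\theta'=\theta)\longrightarrow0
\quad\text{for all }\theta,\theta'\in\cW.
\end{equation}

\noindent
\emph{Step 2: the maps $w_n$ are equivariant up to a controlled error.}
Fix $h\in H$ and put
\[
\hat h(y,i)=\bigl(h\cdot y,\ i+\chi(\gamma(h,y))\bigr).
\]
This is a measure preserving bijection of $Y\times\Z$, and
$\hat h_*\Prob_n-\Prob_n\to0$ in total variation. Define
$\varepsilon_n\colon Y\times\Z\to H$ by
\[
w_n(\hat hz)=h\,w_n(z)\,\varepsilon_n(z).
\]
We claim that $(\varepsilon_n)$ is \emph{tight}: for each $\delta>0$ there is a
finite set $E\subset H$ with
$\limsup_n\Prob_n(\varepsilon_n\notin E)\le\delta$.

Let $g=\gamma(h,y)$ and $i\ge0$, and suppose that $g$ is a translation on
$[n,\infty)$. Then $gb_{n,i}g^{-1}=b_{n,i+\chi(g)}$, and so
\[
w_n(\hat h(y,i))=\kappa(b_{n,i+\chi(g)}\,ghy)=h\,\kappa(gb_{n,i}y).
\]
Thus $\varepsilon_n(y,i)=e_g(b_{n,i}y)$, where
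$e_g(\omega)=\kappa(\omega)^{-1}\kappa(g\omega)$ is an $H$-invariant function.
Outside a set of small measure, $\gamma(h,y)$ lies in a finite set
$C\subset G$, and for large $n$ all elements of $C$ are translations on
$[n,\infty)$. Taking $E$ large makes the $\mu$-measure of
\[
B=\{\omega:e_g(\omega)\notin E\text{ for some }g\in C\}
\]
as small as we like. As $\mu(b_{n,i}^{-1}B)=\mu(B)$, inequality \eqref{eq:ac}
shows that $m(Y\cap b_{n,i}^{-1}B)$ is small uniformly in $n$ and $i$. This
proves the claim.

\smallskip\noindent
\emph{Step 3: for each leaf $\theta$, the probability
$a_n(\theta)=\Prob_n(\theta\in w_n\cS)$ tends to $0$.}
With $h$ as in Step 2 we have
\[
a_n(h\theta)=\Prob_n\{z:h\theta\in w_n(\hat hz)\cS\}+o(1)
=\Prob_n(w_n^{-1}\theta\in\varepsilon_n\cS)+o(1).
\]
The last event differs from $\{w_n^{-1}\theta\in\cS\}$ only where
$\varepsilon_n\notin E$ or $w_n^{-1}\theta$ lies in the finite set
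$\bigcup_{e\in E}(e\cS\sd\cS)$. By tightness and \eqref{eq:escape}, it follows
that $a_n(h\theta)-a_n(\theta)\to0$.

Now take distinct $h_1,\dots,h_k\in H$ supported in the image of $\theta$. The
leaves $h_j\theta$ are distinct and have the same image. A standard leaf is
determined by its image, so at most one of the $h_j\theta$ lies in $w_n\cS$.
Hence $\sum_ja_n(h_j\theta)\le1$, and $\limsup_n a_n(\theta)\le1/k$ for every
$k$.

\smallskip\noindent
\emph{Step 4: random thinning.}
Consider the finite set $Z_n(z)=\cS\setminus w_n(z)\cS$. By Step 3, it contains
any given standard leaf with probability tending to $1$. Moreover,
\begin{equation}\label{eq:diff}
|Z_n(\hat hz)\sd hZ_n(z)|\le|h\cS\sd\cS|+|\varepsilon_n(z)\cS\sd\cS|.
\end{equation}
Fix $p\in(0,1)$. Choose $z$ according to $\Prob_n$, keep each
$\theta\in Z_n(z)$ independently with probability $p$, and let $A$ be the set
of points $\theta(1/2)$ for the leaves that are kept. Let $\lambda_{n,p}$ be
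the distribution of $A$.

If we use the same random choices on the common leaves, the thinnings of
$Z_n(\hat hz)$ and $hZ_n(z)$ differ with probability at most $p$ times the left
side of \eqref{eq:diff}. By Step 2, therefore,
\[
\lim_{p\to0}\limsup_{n\to\infty}\|h\lambda_{n,p}-\lambda_{n,p}\|_1=0 .
\]
On the other hand, every non-empty open interval contains $\theta(1/2)$ for
infinitely many standard $\theta$. So for fixed $p$, the set $A$ meets that
interval with probability tending to $1$. By Lemma~\ref{lem:round},
$r(hA)=h\,r(A)$ with probability tending to $1$. The probability measures
$\nu_{n,p}=r_*\lambda_{n,p}$ on $H$ thus satisfy
\[
\lim_{p\to0}\limsup_{n\to\infty}\|h\nu_{n,p}-\nu_{n,p}\|_1=0
\quad\text{for every }h\in H.
\]
By Reiter's criterion $H$ is amenable, contrary to Theorem~\ref{thm:na}.
\end{proof}

\begin{prop}\label{prop:half}
Each of the subgroups $R_0$ and $L_0$ of $G$ fixes a section.
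\end{prop}

\begin{proof}
For $s\in\dy$, let $\Omega_s$ be the essential union of the sets
$\{\omega:\xi(\omega,\cdot)\ne0\}$, over all $\xi\in\cH$ fixed by $R_s$. It is
$H$-invariant, it increases with $s$, and $g\Omega_s=\Omega_{g(s)}$. Since $G$
is transitive on $\dy$ and preserves the finite measure $\mu$, all the
$\Omega_s$ coincide. So $\Omega_0$ is invariant under $G\times H$. If its
complement were not null, it would be a self-coupling contradicting
Proposition~\ref{prop:vector}.

Summing the absolute values of countably many fixed vectors, suitably weighted,
we obtain a vector $\xi\ge0$ fixed by $R_0$ with $\xi(\omega,\cdot)\ne0$ almost
everywhere. The function $\xi(\omega,\cdot)$ attains its maximum on a finite
non-empty set of leaves. The least of the numbers $\theta(1/2)$, for $\theta$
in this set, defines a section fixed by $R_0$. For $L_0$, twist the action of
$G$ by the automorphism induced by $t\mapsto-t$.
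\end{proof}

\begin{prop}\label{prop:stab}
The subgroup $L_0\times R_0$ of $G$ fixes a section.
\end{prop}

\begin{proof}
Let $\Sigma$ be the set of $L_0$-invariant sections with values in
$[-\infty,\infty]$, and let $\Sigma_0$ be the non-empty subset of finite ones.
Every subset of $\Sigma$ has an essential supremum and an essential infimum in
$\Sigma$, attained along a countable subfamily. As $R_0$ commutes with $L_0$,
it acts on $\Sigma$, preserving the order and $\Sigma_0$.

Let $\alpha$ be a section fixed by $R_0$. For $\sigma\in\Sigma$, the set
$\{\alpha<\sigma\}$ is $H$-invariant. Let $q_\sigma$ be the conditional
expectation of its indicator function with respect to the $L_0$-invariant
subsets of $\Omega/H$. The map $\sigma\mapsto q_\sigma$ is monotone and
$R_0$-equivariant. Hence
\[
\sigma^+=\sup\Sigma_0,\qquad\sigma^-=\inf\Sigma_0,\qquad
\beta=\sup\{\sigma\in\Sigma:q_\sigma\le\tfrac12\}
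\]
are all fixed by $L_0\times R_0$. It is enough to show that at almost every
point one of the three is finite, for then we take the first finite one.

Let $D$ be the invariant set on which $\sigma^+=\infty$ and $\sigma^-=-\infty$.
Outside $D$, one of $\sigma^\pm$ is finite. Choose
$\sigma_k,\sigma_k'\in\Sigma_0$ increasing to $\sigma^+$ and decreasing to
$\sigma^-$, respectively. On $D$ we have $q_{\sigma_k}\to1$ and
$q_{\sigma'_k}\to0$.

On the set $\{q_{\sigma'_k}\le\frac12\}$ we have $\beta\ge\sigma'_k$, because
the section equal to $\sigma'_k$ there and to $-\infty$ elsewhere occurs in the
definition of $\beta$. On the set $\{q_{\sigma_k}>\frac12\}$ we have
$\beta\le\sigma_k$. Indeed, for any $\sigma\in\Sigma$, the part of this set
where $\sigma>\sigma_k$ is $L_0$-invariant, so
$q_\sigma\ge q_{\sigma_k}>\frac12$ on it; if $q_\sigma\le\frac12$, that part
must be null. Therefore $\beta$ is finite on $D$.
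\end{proof}

\section{The Self-couplings of $F$}\label{sec:main}

We can now state our main theorem.

\begin{thm}\label{main}
Let $\Omega$ be any self-coupling of $F$.
\begin{enumerate}
\item There is a unique map $\Phi\colon\Omega\to\Homeo(\R)$ such that
\[
\Phi(gh\omega)=h\,\Phi(\omega)\,g^{-1}\quad\text{for all }g\in G,\ h\in H.
\]
\item If the action of $G'$ on $\Omega/H$ has finitely many strongly ergodic
components, then $\Phi(\omega)$ is almost always an eventually integrally
periodically affine element of $P$.
\end{enumerate}
\end{thm}

For the coupling of a commensuration, $\Omega/H$ is finite, so the hypothesis
of (2) holds. Evaluating $\Phi$ at the base point then gives the following
theorem.

\begin{thm}[Burillo--Cleary--R\"over {\cite[Theorem 3.1]{bcr}}]\label{thm:bcr}
Every isomorphism between finite-index subgroups of $F$ is conjugation by an
eventually integrally periodically affine element of $P$, and $\Com(F)$ is
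isomorphic to the group of all such elements.
\end{thm}

We do not reprove the piecewise linearity in Theorem~\ref{thm:bcr}. Part (1) is
independent of that theorem and takes the place of the McCleary--Rubin theorem,
while for part (2) we reduce to commensurations and then quote it. Every
$\alpha\in\Com(F)$ occurs as a value of $\Phi$, namely for the coupling
$F\alpha F$.

The idea for (1) is to translate the section of Proposition~\ref{prop:stab} by
$G$, which gives one section for each dyadic number. These turn out to be
monotone and dense, because $F$ preserves no interesting finite measure. We
take the latter fact from a result of Megrelishvili.

\begin{thm}[Megrelishvili \cite{meg}]\label{thm:meg}
Every strongly continuous unitary representation of the group
$\Homeo_+[0,1]\cong\Homeo_+(\R)$ is trivial.
\end{thm}

\begin{lemma}\label{lem:fixed}
Let $\Homeo_+(\R)$ act continuously on a Polish space $Z$. Every finite
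$F$-invariant Borel measure on $Z$ is concentrated on the fixed points of
$\Homeo_+(\R)$. In particular, a $G$-invariant and $H$-equivariant map
$\Omega\to Z$ takes its values in the set of fixed points.
\end{lemma}

\begin{proof}
Since $F$ is dense, the measure is invariant under $\Homeo_+(\R)$. Bounded
continuous functions are dense in $L^2(Z)$, so the representation on $L^2(Z)$
is strongly continuous, and hence trivial. Thus almost every point is fixed by
the countable group $F$, and so by its closure. For the last assertion, push
forward the restriction of $m$ to $Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\sigma_0$ be a section fixed by the stabilizer of $0$ in $G$. For
$s\in\dy$, put $\sigma_s=g\sigma_0$, where $g\in G$ is any element with
$g(0)=s$. Then
\begin{equation}\label{eq:equiv}
\sigma_{g(s)}(gh\omega)=h(\sigma_s(\omega)).
\end{equation}

We first show that, for every set $A\subset\Omega$ of finite measure and every
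compact $K\subset\R$,
\begin{equation}\label{eq:infty}
\frac1N\sum_{t=1}^Nm\{\omega\in A:\sigma_t(\omega)\in K\}\longrightarrow0 .
\end{equation}
Finitely many translates of $Y$ almost cover $A$, and each is a fundamental
domain for $G$, so we may assume that $A=Y$. Let $\nu_N$ be the average of the
measures $(\sigma_t)_*(m|_Y)$ over $t=1,\dots,N$. For $h\in H$, $y\in Y$ and
all sufficiently large integers $t$, equation \eqref{eq:equiv} gives
\[
h(\sigma_t(y))=\sigma_{t+\chi(\gamma(h,y))}(h\cdot y).
\]
As $y\mapsto h\cdot y$ preserves the measure, $h\nu_N-\nu_N\to0$ in total
variation. The $\nu_N$ have constant finite mass, and $K$ has infinitely many
disjoint integer translates. Hence $\nu_N(K)\to0$, which is \eqref{eq:infty}.

Next we prove monotonicity. For distinct dyadic $s,s',t$, let $B(s,s',t)$ be
the $H$-invariant set on which $\sigma_t$ lies in the closed interval with
endpoints $\sigma_s$ and $\sigma_{s'}$. By \eqref{eq:equiv} and transitivity on
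triples, $\mu(B(s,s',t))$ has the same value $c$ for all $s<s'<t$. For every
$M$ and every integer $t\ge1$,
\[
c\le m\{x\in X:\max(|\sigma_{-1}(x)|,|\sigma_0(x)|)>M\}
+m\{x\in X:|\sigma_t(x)|\le M\}.
\]
Average over $t$, apply \eqref{eq:infty} and let $M\to\infty$ to see that
$c=0$. The same argument at $-\infty$ shows that $B(s,s',t)$ is null when
$t<s<s'$. So, almost everywhere, on each increasing triple neither of the two
outer values of $s\mapsto\sigma_s(\omega)$ lies weakly between the other two
values. This function is therefore strictly monotone on every triple, and hence
on $\dy$.

The closure of $\{\sigma_s(\omega):s\in\dy\}$ in $[-\infty,\infty]$ is a
$G$-invariant and $H$-equivariant function of $\omega$, with values in the
compact space of non-empty closed subsets of $[-\infty,\infty]$. It meets $\R$,
so by Lemma~\ref{lem:fixed} it is all of $[-\infty,\infty]$. A strictly
monotone map $\dy\to\R$ with dense image extends to a homeomorphism of $\R$.
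Let $\Phi(\omega)$ be the extension of $s\mapsto\sigma_s(\omega)$. The required
equivariance is \eqref{eq:equiv}.

If $\Phi'$ is another equivariant map, then
$\omega\mapsto\Phi'(\omega)\Phi(\omega)^{-1}$ is $G$-invariant, and it is
$H$-equivariant for the conjugation action on $\Homeo(\R)$. Only the identity
commutes with all of $\Homeo_+(\R)$, so $\Phi'=\Phi$ by Lemma~\ref{lem:fixed}.
This proves (1).

For (2), we show that $\Phi$ takes only countably many values. For $x\in X$ we
have
\begin{equation}\label{eq:onX}
\Phi(g\cdot x)=\kappa(gx)^{-1}\Phi(x)g^{-1}.
\end{equation}
Let $p_n(x)$ be the restriction to $[n,\infty)$ of the function
$\Phi(x)-\lfloor\Phi(x)(n)\rfloor$, regarded as a point of the Polish space of
continuous functions on $[n,\infty)$. An element $g\in G'$ is trivial near
$+\infty$, and $\kappa(gx)$ is an integer translation near both ends. So
$p_n(g\cdot x)=p_n(x)$ for all large $n$. Consequently, for any Borel sets
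$B_n$, the sets $A_n=p_n^{-1}(B_n)$ satisfy $\mu(g\cdot A_n\sd A_n)\to0$ for
all $g\in G'$.

If all atoms of a probability measure on a Polish space have mass at most
$1-\delta$, where $\delta\le\frac13$, then some Borel set has measure in
$[\delta,1-\delta]$. Thus on each strongly ergodic component, the normalized
distribution of $p_n$ has an atom whose mass tends to $1$. It follows that $X$
is the union of sets $X_n$ such that $\Phi(x)|_{[n,\infty)}$ takes countably
many values on $X_n$.

By Poincar\'e recurrence, for almost every $x\in X_n$ there is $k\ge n$ with
$u^k\cdot x\in X_n$. By \eqref{eq:onX},
$\Phi(x)=\kappa(u^kx)\Phi(u^k\cdot x)u^k$, so $\Phi(x)|_{[0,\infty)}$ lies in a
fixed countable set. The same argument applies to $(-\infty,0]$. Hence $\Phi$
takes countably many values on $X$, and so on $\Omega$.

Let $\alpha$ be a value taken on a set of positive measure. The sets
$\Phi^{-1}(H\alpha g^{-1})$, for $g\in G$, are translates of one another in
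$\Omega/H$ of equal positive measure, and distinct cosets give disjoint sets.
So there are only finitely many cosets $H\alpha g^{-1}$, which means that
$F\cap\alpha^{-1}F\alpha$ has finite index in $F$. Exchanging the roles of $G$
and $H$, so does $F\cap\alpha F\alpha^{-1}$. By Theorem~\ref{thm:bcr},
conjugation by $\alpha$ agrees on a finite-index subgroup with conjugation by
an eventually integrally periodically affine $\beta\in P$. That subgroup
contains the infinite simple group $F'$, whose centralizer in $\Homeo(\R)$ is
trivial. Therefore $\alpha=\beta$.
\end{proof}

Here is the same result in terms of cocycles. It applies in particular to the
cocycle of any orbit equivalence between two free probability measure
preserving actions of $F$.

\begin{corol}\label{cor:cocycle}
Let $F$ act on a standard probability space $X$, preserving the measure, and
let $c\colon F\times X\to F$ be a cocycle such that $g\mapsto c(g,x)$ is almost
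always bijective. Then there is a unique map $\varphi\colon X\to\Homeo(\R)$
with
\[
c(g,x)=\varphi(gx)\,g\,\varphi(x)^{-1}.
\]
If $F'$ acts strongly ergodically, then $\varphi$ takes its values in
$\Com(F)$.
\end{corol}

\begin{proof}
On $X\times F$, put $g(x,f)=(gx,fc(g,x)^{-1})$ and $h(x,f)=(x,hf)$. The set
$X\times\{1\}$ is a fundamental domain for both actions. The formula
$\Phi(x,f)=f\varphi(x)$ matches the maps $\varphi$ of the statement with the
equivariant maps of Theorem~\ref{main}.
\end{proof}

\section{Groups Measure Equivalent to $F$}\label{sec:groups}

Theorem~\ref{main} lets us transfer the action on the line to any group in the
measure equivalence class of $F$.

\begin{thm}\label{thm:groups}
If a countable group $\Lambda$ is measure equivalent to $F$, then there is a
homomorphism $\rho\colon\Lambda\to\Homeo(\R)$ whose kernel is amenable and
whose image has closure containing $\Homeo_+(\R)$.
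\end{thm}

\begin{proof}
We construct $\rho$ by the method of \cite{furman,bfs}. Let $\Omega$ be a
coupling of $\Lambda$ and $F$, with fundamental domains $Y$ for $\Lambda$ and
$X$ for $F$. The quotient of $\Omega^2$ by the diagonal action of $\Lambda$ is
a self-coupling of $F$. So there is a $\Lambda$-invariant map
$\Phi\colon\Omega^2\to\Homeo(\R)$ with
$\Phi(f\omega,f'\omega')=f\Phi(\omega,\omega')f'^{-1}$. The map
\[
\Theta(\omega_1,\omega_2,\omega_3)=
\Phi(\omega_1,\omega_2)\Phi(\omega_2,\omega_3)\Phi(\omega_1,\omega_3)^{-1}
\]
is invariant under $\Lambda$ and under the copies of $F$ acting on $\omega_2$
and $\omega_3$. Together these have the fundamental domain $Y\times X\times X$,
of finite measure. The copy of $F$ acting on $\omega_1$ conjugates $\Theta$. By
Lemma~\ref{lem:fixed}, $\Theta$ is the identity almost everywhere.

Put $\Psi=\Phi(\cdot,\omega_3)$ for a generic $\omega_3$. Then
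$\Psi(f\omega)=f\Psi(\omega)$ and
$\Phi(\omega,\omega')=\Psi(\omega)\Psi(\omega')^{-1}$. By the
$\Lambda$-invariance of $\Phi$, the element
$\rho(\lambda)=\Psi(\lambda\omega)^{-1}\Psi(\omega)$ does not depend on
$\omega$, and $\rho$ is a homomorphism.

Let $K$ be the closure of $\rho(\Lambda)$. The map
$\omega\mapsto\Psi(\omega)K$ to the Polish space $\Homeo(\R)/K$ is
$\Lambda$-invariant and $F$-equivariant. By Lemma~\ref{lem:fixed}, some
conjugate of $K$ contains $\Homeo_+(\R)$. This subgroup is normal, so it lies
in $K$.

It remains to treat the kernel. Define $\kappa\colon\Omega\to F$ by
$\omega\in\kappa(\omega)X$. Let $D_j$ be increasing finite subsets of $\R$ with
dense union, and put
\[
\kappa_j(\omega)=\kappa(\omega)\,
r\bigl(\kappa(\omega)^{-1}\Psi(\omega)D_j\bigr).
\]
This map is $F$-equivariant, so $X_j=\kappa_j^{-1}(1)$ is a fundamental domain
for $F$. Let $\lambda\in\ker\rho$, so that $\Psi(\lambda\omega)=\Psi(\omega)$.
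Lemma~\ref{lem:round}, applied to $h=\kappa(\lambda\omega)^{-1}\kappa(\omega)$,
gives $\kappa_j(\lambda\omega)=\kappa_j(\omega)$ for all large $j$, depending
on $\omega$. The set where this equality fails is $F$-invariant, and its
measure in $\Omega/F$ tends to $0$. Hence $m(\lambda X_j\sd X_j)\to0$, while
$m(X_j)=m(X)$. So $\ker\rho$ has almost invariant vectors in $L^2(\Omega)$,
which is a multiple of its regular representation, and it is amenable.
\end{proof}

The kernel can be any countable amenable group $A$, because $F\times A$ is
measure equivalent to $F$ by \cite{td}. Note also that
Theorem~\ref{thm:na} cannot be avoided: an amenable $F$ would be measure
equivalent to $\Z$, which fails the conclusion of Theorem~\ref{thm:groups}.

\begin{corol}
The group $F$ is not measure equivalent to $T$, to $V$, or to a direct product
of two nonamenable countable groups, such as $F\times F$.
\end{corol}

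\begin{proof}
The groups $T$ and $V$ are simple and contain elements of order $3$, while
$\Homeo(\R)$ contains none. So they have no non-trivial action on $\R$.

Suppose that $\Lambda_1\times\Lambda_2$ is measure equivalent to $F$, with both
factors nonamenable. The closures $N_i$ of $\rho(\Lambda_i)$ are non-trivial,
commute with each other, and are normalized by $\Homeo_+(\R)$. Choose
$\phi\in N_i$ and a bounded open interval $J$ with
$\phi(J)\cap J=\varnothing$. For $f,g\in\Homeo_+(\R)$ supported in $J$, we have
$[f,g]=[[f,\phi],g]\in N_i$. Conjugating, we can replace $J$ by any bounded
open interval, so $N_i$ contains $[F',F']=F'$. As $F'$ is not abelian, $N_1$
and $N_2$ do not commute, a contradiction.
\end{proof}

\section{Couplings and Quasi-isometries}\label{sec:qi}

Let $QI(F)$ be the group of quasi-isometries of $F$ modulo bounded distance.
By \cite[Theorem 5.1]{bcr}, the countable group $\Com(F)$ embeds in it. One
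construction will show both that this embedding is not onto and that
Theorem~\ref{main}(2) fails without its hypothesis.

\begin{thm}\label{thm:exotic}
There is a cocycle $c$ as in Corollary~\ref{cor:cocycle} such that each
$c(g,\cdot)$ takes finitely many values and $\varphi(x)$ is almost surely
affine on no interval. Moreover, $QI(F)$ has the cardinality of the continuum.
\end{thm}

In this section $F$ acts on $[0,1]$. The usual conjugacy with the action on
$\R$ is locally piecewise affine, so this does not affect the statement. Put
$Q=\dy\cap[0,1]$.

A \emph{tree} is a family of closed intervals obtained from $[0,1]$ by
splitting every member into two children at an interior point, in such a way
that the set of all endpoints is $Q$. The standard subintervals of $[0,1]$ form
a tree $\tau_0$. Each tree is $\phi\tau_0$ for a unique increasing
homeomorphism $\phi$ preserving $Q$. Such homeomorphisms act on the space
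$X=\{0,1,2,3\}^Q$ of colorings by $\phi\cdot k=k\circ\phi^{-1}$, preserving the
uniform product measure.

Fix $k\in X$. A \emph{cell} of a tree $\tau$ is a quadruple $a<b<c<d$, colored
$0,1,2,3$ in this order, whose \emph{sides} $[a,b]$, $[b,c]$, $[c,d]$ and
$[a,d]$ belong to $\tau$. Exactly one of $[a,c]$ and $[b,d]$ then belongs to
$\tau$; we call it the \emph{diagonal} of the cell. A diagonal determines its
cell, through its parent and its children. The colors show that a diagonal is
never a side of a cell, and that two siblings cannot both be diagonals. We may
therefore exchange $[a,c]$ and $[b,d]$ in all cells at once. The result is a
tree $\tau^k$ with the same cells as $\tau$, and
\begin{equation}\label{eq:flip}
(\tau^k)^k=\tau,\qquad\phi(\tau^k)=(\phi\tau)^{\phi\cdot k}.
\end{equation}
Define $\phi_k$ by $\phi_k\tau_0=\tau_0^k$. For $q\in Q$, the point $\phi_k(q)$
is determined by the colors of a finite set depending only on $q$. In
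particular it takes finitely many values as $k$ varies. Put
\[
c(g,k)=\phi_{g\cdot k}^{-1}\,g\,\phi_k\qquad(g\in F,\ k\in X).
\]

\begin{lemma}\label{lem:flip}
For each $g\in F$, the maps $c(g,k)$ form a finite subset of $F$ as $k$ varies.
With $k^*=\phi_k^{-1}\cdot k$, we have $\phi_{k^*}=\phi_k^{-1}$, and the maps
$c(\cdot,k)$ and $c(\cdot,k^*)$ are mutually inverse bijections of $F$.
\end{lemma}

\begin{proof}
Choose $j$ so that $g^{-1}$ maps every standard interval of length $2^{-j}$
affinely onto a standard interval. These intervals belong to both $\tau_0$ and
$g\tau_0$, and the two trees agree inside each of them. Color with
$l=g\cdot k$. An interval of $\tau_0$ of length $2^{-j-1}$ is then a diagonal
in one tree if and only if it is a diagonal in the other. Take those which are
not diagonals, together with the children of those which are. This is a
partition of $[0,1]$ into at most $2^{j+2}$ intervals, none of which is a
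diagonal in either tree.

These intervals belong to both $\tau_0^l=\phi_l\tau_0$ and
$(g\tau_0)^l=g\phi_k\tau_0$, and the two flipped trees agree inside each of
them. Hence $\phi_l^{-1}g\phi_k$ maps one partition into at most $2^{j+2}$
standard intervals onto another, preserving the standard subdivision of each
piece. So it is affine on each piece, and it belongs to a finite subset of $F$
that depends only on $j$.

By \eqref{eq:flip},
$\phi_k\phi_{k^*}\tau_0=(\phi_k\tau_0)^k=\tau_0$. So $\phi_{k^*}=\phi_k^{-1}$
and $k^{**}=k$. Finally $c(g,k)\cdot k^*=(g\cdot k)^*$, whence
\[
c\bigl(c(g,k),k^*\bigr)=\phi_{g\cdot k}\,c(g,k)\,\phi_k^{-1}=g .
\]
Replacing $k$ by $k^*$ gives the other composition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exotic}]
By its definition $c$ is a cocycle. By Lemma~\ref{lem:flip} it satisfies the
hypotheses of Corollary~\ref{cor:cocycle}, with $\varphi(k)=\phi_k^{-1}$.

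For a standard interval $I$, consider the quadruple formed by the endpoints of
$I$ and of the two halves of its right half. It is a cell of $\tau_0$ with
probability $4^{-4}$, and these events are independent for disjoint intervals
$I$. When it is a cell, $\tau_0^k$ contains a non-standard subinterval of $I$.
So almost surely every standard interval contains a non-standard member of
$\tau_0^k$.

Suppose that $\phi_k$ is affine on an interval. Since it maps the dyadic points
of this interval onto those of its image, its slope is a power of $2$ and its
constant term is dyadic. It then maps some standard interval affinely onto a
standard interval, inside which $\tau_0^k$ and $\tau_0$ agree. We have just
seen that this has probability zero. This proves the first assertion.

Give $F$ a right-invariant word metric. The identity
$c(sg,k)=c(s,g\cdot k)c(g,k)$ and Lemma~\ref{lem:flip} show that $c(\cdot,k)$
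is Lipschitz for every $k\in X$, and so is its inverse $c(\cdot,k^*)$. Thus
each coloring defines an element of $QI(F)$.

Suppose that $k$ and $l$ define the same element, and put
$\psi=\phi_k\phi_l^{-1}$. Then $c(g,k)c(g,l)^{-1}$ lies in a finite set
$E\subset F$ for all $g\in F$, so
\[
g\psi g^{-1}\in\phi_{g\cdot k}\,E\,\phi_{(g\cdot l)^*}.
\]
It follows that $g\psi g^{-1}(1/2)$ takes only finitely many values. If $\psi$
moved a point $q\in Q$, then the elements $g$ with $g(q)=1/2$ would send
$\psi(q)$ to infinitely many points. Hence $\phi_k=\phi_l$.

Now take infinitely many disjoint standard intervals. We can prescribe freely
which of their quadruples are cells, and this can be read off from $\tau_0^k$:
the quadruple of $I$ is a cell exactly when the right half of $I$ is missing
from $\tau_0^k$. So there are continuum many maps $\phi_k$, and they give
distinct elements of $QI(F)$. Since $F$ is countable, $QI(F)$ cannot be larger.
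\end{proof}

\end{document}
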